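\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}[subsection]
\newtheorem{definition}{Definition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{remark}{Remark}[subsection]
\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\inte}{\operatorname{int}}
\begin{document}
\centerline{\Large\bf The BDF Extension Semigroup of $C_r^*(F_n)$:}

\vspace{0.5cm}

\centerline{\Large\bf Vector Bundles and Non-Borel Classification}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract: } Haagerup and Thorbj{\o}rnsen proved that the
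Brown-Douglas-Fillmore semigroup $Ext(C_r^*(F_n))$, $n\ge2$, is not a group.
We study its structure. For every finite dimensional, locally compact, second
countable space $X$, the ordered monoid of complex vector bundles over $X$
embeds in $Ext(C_r^*(F_n))$. Equivalence of extensions of $C_r^*(F_n)$ by the
compact operators is a complete analytic relation, hence not Borel, and it is
not classifiable by countable structures. Thus the classification of
essentially normal operators has no analogue for free unitaries.

\vspace{0.2cm} \noindent{\bf Keywords:} BDF semigroups, Reduced free group
C$^*$-algebras, Strong convergence, Vector bundles, Borel complexity

\vspace{0.2cm} \noindent{\bf 2020 Mathematics Subject Classification:}
Primary 46L05, 19K33, Secondary 46L54, 03E15

\section{Introduction}

Brown, Douglas and Fillmore \cite{BDF} organized the extensions of a unital
separable C$^*$-algebra $\mathcal A$ by the compact operators into an abelian
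semigroup $Ext(\mathcal A)$. Their computation of it for commutative
$\mathcal A$ classifies essentially normal operators by the essential spectrum
and the Fredholm index. The semigroup has a neutral element by Voiculescu's
theorem \cite{Vo}. For nuclear $\mathcal A$ it is a group \cite{CE}, namely a
K-homology group.

Without nuclearity, inverses can be missing. Examples were found by Anderson
\cite{An}, Wassermann \cite{Wa} and Kirchberg \cite{Ki}, and Haagerup and
Thorbj{\o}rnsen \cite{HT} showed that the reduced free group C$^*$-algebra
$C_r^*(F_n)$, $n\ge 2$, is another. Hadwin, Li, Shen and Wang \cite{HLSW}
carried this over to a large class of reduced free products of AH algebras, by
proving that these are MF in the sense of \cite{BK} but not quasidiagonal.
Further group C$^*$-algebras are treated in \cite{Se,LM}.

These theorems produce a non-invertible element, but they do not say what the
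semigroup looks like. Two pieces of it are understood. The invertible elements
form a K-homology group, and Lupini \cite{Lu} showed that equivalence of
invertible extensions is a Borel relation. Seebach and Thomsen \cite{ST} showed
that the extensions of $C_r^*(F_n)$, taken modulo the asymptotically split
ones, form a group which is computed by the universal coefficient theorem.
Neither result settles the original BDF problem for this algebra:
\begin{enumerate}
\item[] {\em What is the structure of $Ext(C_r^*(F_n))$? Can the extensions of
$C_r^*(F_n)$ be classified by invariants of the kind that classify essentially
normal operators?}
\end{enumerate}

We show that the semigroup contains the unstable bundle theory of all finite
dimensional locally compact spaces, and that the second question has a negative
answer. Throughout, $2\le n<\infty$. We write $\Vect(X)$ for the monoid of
isomorphism classes of complex vector bundles of bounded rank over $X$. In an
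abelian monoid, $x\le y$ means that $x+z=y$ for some $z$.

\vspace{0.2cm}
\textbf{Theorem \ref{bundles}: } {\em Let $X$ be a locally compact, second
countable Hausdorff space of finite covering dimension. There is an injective
monoid homomorphism
$$\Psi_X:\Vect(X)\longrightarrow Ext(C_r^*(F_n))$$
such that $\Psi_X(\mathcal P)\le\Psi_X(\mathcal P')$ if and only if
$\mathcal P$ is isomorphic to a subbundle of $\mathcal P'$.}
\vspace{0.2cm}

For $X$ a point, this already gives a non-invertible element. Other choices of
$X$ show that the semigroup has perforation and torsion phenomena of every
order, and that cancellation fails (Corollary \ref{alg}). Non-compact spaces
lead to the next result.

\vspace{0.2cm}
\textbf{Theorem \ref{analytic}: } {\em Equivalence of extensions of
$C_r^*(F_n)$ is a complete analytic relation. In particular, it is not Borel.}

\vspace{0.2cm}
\textbf{Theorem \ref{turb}: } {\em Extensions of $C_r^*(F_n)$ are not
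classifiable by countable structures.}
\vspace{0.2cm}

By Theorem \ref{analytic}, there is no Borel assignment of complete invariants
for which equality of invariants is a Borel condition. By Theorem \ref{turb},
countable groups, graphs or other countable structures cannot serve as complete
invariants either. All the extensions used in the proofs have Fredholm index
zero on the generators.

The three theorems come from a classification of one large family of
extensions. To a representation $E$ of an infinite quiver we attach an
extension $\varphi_E$. Each vertex carries its own tuple of random unitaries,
repeated $\dim E_v$ times, and one generator of the group links the vertices
along the edges. The size of the random matrices doubles from each layer of the
quiver to the next, so that the links stay visible at infinity.

\vspace{0.2cm}
\textbf{Theorem \ref{coding}: } {\em The map $E\mapsto[\varphi_E]$ is additive,
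and $[\varphi_E]\le[\varphi_{E'}]$ implies that $E$ embeds asymptotically in
$E'$. If $\dim E_v=\dim E'_v$ for all $v$, then $[\varphi_E]=[\varphi_{E'}]$ if
and only if $E$ and $E'$ are asymptotically equivalent.}
\vspace{0.2cm}

Several ideas are borrowed. Using a spectral gap to make finite dimensional
blocks rigid modulo the compact operators goes back to Wassermann \cite{Wa}; see
also \cite{MT}. Farah \cite{Fa} passes in this way from an essentially commuting
operator to its partial traces, and the first step of our Proposition
\ref{rigid} is a version of his argument. Those papers use property (T), which
we replace by the random quantum expanders of Hastings \cite{Ha} and Pisier
\cite{Pi}. Our norm estimates rest on the Collins-Male extension \cite{CM} of
the theorem of \cite{HT}. The trees in Section 6 are modelled on the coset trees
of Solecki \cite{So} and on phantom cohomology classes, whose complexity is
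studied in \cite{BLP}.

We treat only the reduced free products of copies of $C(\mathbb T)$, and not the
more general reduced free products of \cite{HLSW}. Nor do we describe every
element of $Ext(C_r^*(F_n))$.

The paper is arranged as follows. Section 2 fixes notation and collects facts
on random matrices. In Section 3 we select the random unitaries, once and for
all. Section 4 constructs and classifies the extensions $\varphi_E$. Vector
bundles are treated in Section 5, and Borel complexity in Section 6.

\section{Notation and Preliminaries}

We write $\Tr$ for the usual trace and $\tr$ for the normalized trace of a
matrix. The left regular representation of a group is denoted by $\lambda$.

\subsection{Extensions}
An extension of a unital separable C$^*$-algebra $\mathcal A$ is a unital
$*$-monomorphism from $\mathcal A$ into the Calkin algebra of a separable
infinite dimensional Hilbert space. Two extensions are equivalent if a unitary
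between the Hilbert spaces carries one to the other. The equivalence classes
form the abelian monoid $Ext(\mathcal A)$ under direct sum. By \cite{Vo}, its
zero is the class of any faithful unital representation whose range contains no
nonzero compact operator. An element $x$ is invertible exactly when $x\le0$.

\subsection{Strong convergence}
Finite families $Y_N$ of $N\times N$ matrices {\em converge strongly} to a family
$y$, in a C$^*$-algebra $\mathcal A$ with a faithful tracial state, if the
normalized trace and the norm of every $*$-polynomial in $Y_N$ converge to those
of the same polynomial in $y$. We use two known facts.
\begin{enumerate}
\item[(S1)] \cite[Theorem 1.4]{CM} Suppose that $Y_N\to y$ strongly, almost
surely. Let $Z_N$ be a tuple of independent Haar unitary matrices, independent
of $Y_N$. Then almost surely $(Y_N,Z_N)\to(y,z)$ strongly, where $z$ is a tuple
of free Haar unitaries, free from $y$.
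\item[(S2)] \cite[Proposition 7.3]{Ma} If $Y_N\to y$ strongly, then the matrix
units of $\mathcal M_r(\C)$ together with $1_r\otimes Y_N$ converge strongly in
$\mathcal M_r(\mathcal A)$.
\end{enumerate}
Conversely, if a family in $\mathcal M_r(\C)\otimes\mathcal M_N(\C)$ converges
strongly together with the matrix units of $\mathcal M_r(\C)$, then the family
of its $N\times N$ blocks converges strongly. This follows by compressing to the
first diagonal corner.

\begin{lemma}\label{blocks}
Fix positive integers $r_1,\ldots,r_p$. For each $N$ in an infinite set, take
Haar unitary matrices of sizes $r_1N,\ldots,r_pN$, all independent. Almost
surely, the family of all their $N\times N$ blocks converges strongly to a
non-random limit.
\end{lemma}
\begin{proof}
We argue by induction on $p$. Amplify the blocks of the first $p-1$ matrices by
$\mathcal M_{r_p}(\C)$ using (S2), adjoin the last matrix using (S1), and pass
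to blocks again.
\end{proof}

\begin{lemma}\label{twist}
Let $G$ be a free group with basis $\mathcal S$, and let $\mathcal A$ be a unital
C$^*$-algebra with a faithful tracial state. Let $z_\gamma$, $\gamma\in G$, be
the canonical unitaries in $\mathcal A*_{red}C_r^*(G)$. Given unitaries
$X_g\in\mathcal M_M(\mathcal A)$, $g\in\mathcal S$, define a representation
$\sigma$ of $G$ by $\sigma(g)=X_g(1_M\otimes z_g)$. Then
$\|\sigma(f)\|=\|\lambda(f)\|$ for all $f\in\C[G]$.
\end{lemma}
\begin{proof}
Let $\tau$ be the free product trace, which is faithful. We claim that
$$\tau(y_0z_{\gamma_1}y_1\cdots z_{\gamma_p}y_p)=0\qquad
\text{if } y_i\in\mathcal A\text{ and }\gamma_1\cdots\gamma_p\ne 1.$$
If some $\gamma_i$ is trivial, or some $y_i$ with $0<i<p$ is a scalar, the
product can be rewritten with a smaller $p$. By induction and linearity, we may
therefore assume that every $\gamma_i\neq1$ and that $\tau(y_i)=0$ for $0<i<p$.
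The claim then follows from freeness.

Each entry of $\sigma(\gamma)$ is a sum of such products with
$\gamma_1\cdots\gamma_p=\gamma$. Hence $(\tr\otimes\tau)(\sigma(\gamma))=0$ for
$\gamma\ne1$. Since $\tr\otimes\tau$ is faithful, the norm of $\sigma(f)$ is
determined by the moments of $\sigma(f^*f)$, and these agree with the moments of
$\lambda(f^*f)$.
\end{proof}

\subsection{Quantum expanders}
\begin{lemma}\label{expander}
There are an integer $k\ge16$ and a constant $\delta>0$ with the following
property. Let $U_1,\ldots,U_k$ be independent Haar unitary matrices of size $N$.
Then each of the following statements fails with probability at most
$e^{-\delta N}$.
\begin{enumerate}
\item[(i)] $\|\sum_iU_i\otimes Y_i\|\le k/2$, where $Y_1,\ldots,Y_k$ are any given
unitary matrices of a common size at most $N$.
\item[(ii)] The map $Y\mapsto\sum_iU_iYU_i^*$ has norm at most $k/2$ on the
matrices of trace zero, with the Hilbert-Schmidt norm.
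\end{enumerate}
\end{lemma}
\begin{proof}
Both norms have expectation at most $C\sqrt k$, for an absolute constant $C$.
For (ii) this is proved in the appendix of \cite{Pi}. For (i) we recall the
standard argument.

Let $G_i=U_i|G_i|$ be independent complex Gaussian matrices with entries of
variance $1/N$. The two polar factors are independent, and
$\mathbb E|G_i|=\chi1$ for a scalar $\chi$. Since $\mathbb E\tr|G_i|^2=1$ and
$\mathbb E\tr|G_i|^4=2$, H\"older's inequality gives $\chi\ge2^{-1/2}$. By
Jensen's inequality it is enough to bound $\mathbb E\|S\|$, where
$S=\sum G_i\otimes Y_i$. By Wick's formula, the trace of any word in the $G_i$
and $G_i^*$ has non-negative expectation. The trace of the corresponding word in
the $Y_i$ and $Y_i^*$ has modulus at most $N$. Therefore
$$\mathbb E\|S\|^{2p}\le\mathbb E\Tr|S|^{2p}
\le N\,\mathbb E\Tr\Big|\sum_iG_i\Big|^{2p}
\le N^2k^p\,\mathbb E\|G_1\|^{2p}.$$
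For $p=1+\lceil\log N\rceil$, the quantity $(\mathbb E\|G_1\|^{2p})^{1/2p}$ is
bounded uniformly in $N$, and the estimate follows.

Choose $k\ge16$ with $C\sqrt k\le k/4$. Both norms are $2\sqrt k$-Lipschitz
functions on $U(N)^k$ for the Hilbert-Schmidt metric. An $L$-Lipschitz function
on this group exceeds its mean by $t$ with probability at most
$\exp(-\delta_0Nt^2/L^2)$, where $\delta_0>0$ is absolute \cite{MM}. Take
$t=k/4$.
\end{proof}

\subsection{A subgroup of finite index}\label{subgroup}
Fix $k$ as in Lemma \ref{expander}, and put $q=6k$. Let
$a,b_1,\ldots,b_{n-1}$ be a basis of $F_n$. Let $G$ be the kernel of the
homomorphism $F_n\to\mathbb Z/q\mathbb Z$ which sends $a$ to $1$ and each $b_l$
to $0$. Then $G$ is free, with basis
$$\mathcal S=\{c\}\cup\{a^{-i}b_la^i:0\le i<q,\ 1\le l<n\},\qquad c=a^q.$$
Put $h_i=a^{-i}b_1a^i\in\mathcal S$ for $0\le i<q$.

A representation $\pi$ of $G$ on $H$ induces a representation
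$\operatorname{Ind}\pi$ of $F_n$ on the sum of $q$ copies of $H$. We call these
copies {\em sheets} and number them $0,\ldots,q-1$. An element $\gamma\in G$ acts
on sheet $s$ by $\pi(a^{-s}\gamma a^s)$. Thus $c$ acts by $\pi(c)$, and $h_i$
acts on sheet $s$ by
\begin{equation}\label{sheets}
\pi(h_{i+s})\ \text{ if }i+s<q,\qquad
\pi(c)^*\pi(h_{i+s-q})\pi(c)\ \text{ if }i+s\ge q.
\end{equation}
Induction is given by a $*$-homomorphism $\C[F_n]\to\mathcal M_q(\C[G])$. It
extends to the reduced C$^*$-algebras, because the regular representation of
$G$ induces that of $F_n$.

Put $I_0=\{0,\ldots,k-1\}$. For $0<s<q$, choose a set
$I_s\subseteq\{0,\ldots,q-1\}$ of $k$ elements such that all $i\in I_s$ fall
under the same case of \eqref{sheets}, and $I_s$ is disjoint from $I_s+s$ modulo
$q$. This can be done greedily: one of the two cases contains at least $3k$
indices, and choosing $i$ excludes only $i\pm s$.

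\section{A Family of Random Unitaries}

Let $\mathcal V=\{(j,\alpha)\in\mathbb N^2:1\le\alpha\le j\}$. We call $j$ the
{\em layer} of $v=(j,\alpha)$, and put $K_v=\C^{2^j}$. For $v\in\mathcal V$ and
$g\in\mathcal S$, let $U_{v,g}$ be a Haar unitary on $K_v$, all of these being
independent.

\subsection{Spectral gaps}
For $0\le s<q$ and $v,v'\in\mathcal V$, define an operator on the
Hilbert-Schmidt space of maps $K_v\to K_{v'}$ by
$$\Theta_{s,v',v}(Y)=\frac1k\sum_{i\in I_s}U_{v',h_{i+s}}\,Y\,U_{v,h_i}^*,$$
where $i+s$ is taken modulo $q$.

\begin{lemma}\label{gap}
Almost surely, the following holds for all but finitely many pairs $(v,v')$. If
$s\ne0$ or $v\ne v'$, then $\|\Theta_{s,v',v}\|\le1/2$. Moreover
$\Theta_{0,v,v}$ has norm at most $1/2$ on the matrices of trace zero.
\end{lemma}
\begin{proof}
In the first case, the $2k$ unitaries involved are independent, by the choice of
$I_s$. Condition on the $k$ unitaries of the smaller size and apply Lemma
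\ref{expander}(i). In the second case apply Lemma \ref{expander}(ii). There are
$O(j^3)$ pairs whose larger layer is $j$, and each fails with probability at
most $q\exp(-\delta2^j)$. The Borel-Cantelli lemma completes the proof.
\end{proof}

\subsection{Norm estimates}
Suppose we are given finite dimensional Hilbert spaces $E_v$, $v\in\mathcal V$,
and a unitary $R$ on $\bigoplus_vK_v\otimes E_v$. These define a representation
$\pi$ of $G$ by
\begin{equation}\label{pi}
\pi(g)=\bigoplus_vU_{v,g}\otimes1\quad(g\in\mathcal S\setminus\{c\}),\qquad
\pi(c)=\Big(\bigoplus_vU_{v,c}\otimes1\Big)R.
\end{equation}
For $i\ge j$, we identify $\C^{2^i}$ with $\C^{2^{i-j}}\otimes\C^{2^j}$ by
cutting the coordinates into consecutive intervals of length $2^j$.

\begin{definition}
Let $j\ge m$. The representation \eqref{pi} is a {\em window of order $m$ at
height $j$} if the following hold.
\begin{enumerate}
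\item[(i)] $\dim E_v\le m$ for all $v$, and $E_{(i,\alpha)}=0$ unless
$j\le i\le j+m$ and $\alpha\le m$.
\item[(ii)] Under the resulting identification
$\bigoplus_vK_v\otimes E_v=\C^M\otimes\C^{2^j}$, the unitary $R$ has the form
$R_0\otimes1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{window}
Almost surely, for every $m$ and every $f\in\C[G]$,
$$\limsup_{j\to\infty}\ \sup_\pi\|\pi(f)\|\le\|\lambda(f)\|,$$
where $\pi$ ranges over the windows of order $m$ at height $j$.
\end{lemma}
\begin{proof}
It suffices to treat one $m$ and one $f$. There are finitely many possible
patterns of dimensions. For each of them $R_0$ ranges over a compact group, and
$\pi(f)$ is Lipschitz in $R_0$, uniformly in $j$. So we may also fix the pattern
and $R_0$. Finally, we may restrict $j$ to a residue class modulo $m+1$. Windows
at different heights then involve independent matrices.

Put $N=2^j$, and take further independent Haar unitaries $Z_g$,
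$g\in\mathcal S$, of size $N$. By invariance of Haar measure, the matrices
$U_{v,g}(1\otimes Z_g)$ have the same joint law as the $U_{v,g}$. Since $R$
commutes with $1_M\otimes Z_c$, the sequence of representations $\pi$ has the
same law as the sequence $\pi'$ defined by
$$\pi'(g)=\pi(g)(1_M\otimes Z_g),\qquad g\in\mathcal S.$$
By Lemma \ref{blocks}, the $N\times N$ blocks of the $\pi(g)$ converge strongly
in some C$^*$-algebra $\mathcal A$. By (S1) and (S2), $\|\pi'(f)\|$ converges
almost surely to $\|\sigma(f)\|$, with $\sigma$ as in Lemma \ref{twist}. That
lemma gives $\|\sigma(f)\|=\|\lambda(f)\|$.
\end{proof}

From now on we fix unitaries $U_{v,g}$ which satisfy Lemmas \ref{gap} and
\ref{window}. Let $f_1,f_2,\ldots$ enumerate the elements of $\C[G]$ with
coefficients in $\mathbb Q[\sqrt{-1}]$. Choose increasing integers $j_m\ge m$
such that every window $\pi$ of order $m$ at height at least $j_m$ satisfies
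\begin{equation}\label{jm}
\|\pi(f_l)\|\le\|\lambda(f_l)\|+1/m\qquad(l\le m).
\end{equation}
Let $\mu(i)$ be the largest $m$ with $j_m+m\le i$, or $0$ if there is none. Then
$\mu$ is non-decreasing, $\mu(i)\le i$, and $\mu(i)\to\infty$.

\section{Extensions Defined by Quivers}

\subsection{The construction}
\begin{definition}
A {\em layered quiver} is a directed graph, with loops allowed, whose vertices
are pairs $(j,\alpha)$ with $1\le\alpha\le\mu(j)$, and which has the following
properties.
\begin{enumerate}
\item[(i)] The layers of the initial vertex $e^-$ and the terminal vertex $e^+$
of an edge $e$ differ by at most one.
\item[(ii)] There is an integer $\kappa$ such that every vertex has layer at least
$\kappa$ and carries at most $2^\kappa$ ends of edges.
\end{enumerate}
A {\em representation} $E$ of the quiver consists of Hilbert spaces $E_v$ with
$\sup_v\dim E_v<\infty$ and contractions $T_e:E_{e^-}\to E_{e^+}$.
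\end{definition}

Limits over vertices or edges are taken as these leave every finite set.

\begin{definition}
Let $E=(E_v,T_e)$ and $E'=(E'_v,T'_e)$ be representations of the same layered
quiver. An {\em asymptotic embedding} of $E$ in $E'$ is a family of maps
$w_v:E_v\to E'_v$ with
$$\|w_v^*w_v-1\|\to0\qquad\text{and}\qquad\|T'_ew_{e^-}-w_{e^+}T_e\|\to0.$$
It is an {\em asymptotic equivalence} if every $w_v$ is unitary.
\end{definition}

Fix a layered quiver. For an edge $e$, let $j(e)$ be the smaller of the layers of
its ends, and put $L_e=\C^{2^{j(e)-\kappa}}$. Cut the coordinates of each $K_v$
into $2^\kappa$ intervals of equal length, and allot distinct intervals to the
ends of edges at $v$. Let $J_e^\pm:L_e\to K_{e^\pm}$ send the standard basis of
$L_e$, in order, to the first $\dim L_e$ coordinates of the allotted interval.
These isometries have mutually orthogonal ranges, and
\begin{equation}\label{fraction}
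\dim K_{e^\pm}\le2^{\kappa+1}\dim L_e.
\end{equation}

Let $E$ be a representation of the quiver. We define a unitary $R_E$ on
$\bigoplus_vK_v\otimes E_v$. On the subspace
$$(J_e^-L_e\otimes E_{e^-})\oplus(J_e^+L_e\otimes E_{e^+})
\cong L_e\otimes(E_{e^-}\oplus E_{e^+})$$
it acts by the Halmos dilation
\begin{equation}\label{halmos}
1_{L_e}\otimes\begin{pmatrix}(1-T_e^*T_e)^{1/2}&T_e^*\\
T_e&-(1-T_eT_e^*)^{1/2}\end{pmatrix}.
\end{equation}
On the orthogonal complement of all these subspaces it is the identity. Let
$\pi_E$ be the representation \eqref{pi} of $G$ with $R=R_E$, and put
$$\rho_E=\operatorname{Ind}\pi_E\oplus\lambda.$$
This is a unitary representation of $F_n$ on a Hilbert space $H_E$.

\begin{proposition}\label{ext}
Modulo the compact operators, $\rho_E$ defines an extension $\varphi_E$ of
$C_r^*(F_n)$.
\end{proposition}
\begin{proof}
We show that the essential norm of $\pi_E(f)$ is at most $\|\lambda(f)\|$ for
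every $f\in\C[G]$. By Section \ref{subgroup}, $\rho_E$ then defines a
$*$-homomorphism from $C_r^*(F_n)$ into the Calkin algebra. It is injective
because of the summand $\lambda$.

We may assume that $f$ is one of the $f_l$. Suppose it is supported on words of
length at most $\ell$ in $\mathcal S$. Then $\pi_E(f)$ changes the layer by at
most $\ell$. For an interval $I$ of integers, let $P_I$ be the projection onto
the layers in $I$.

Fix $L$, and let $I=[i,i+L]$. Keep only the layers in $[i-\ell,i+L+\ell]$, and
replace \eqref{halmos} by the identity for the edges which leave these layers.
We obtain a representation $\pi$ with $\pi(f)P_I=\pi_E(f)P_I$. Put
$$j=i-\ell-\kappa,\qquad m=\mu(i+L+\ell).$$
For large $i$ we have $m\ge L+2\ell+\kappa$ and $m\ge\sup_v\dim E_v$. The
definition of $\mu$ then gives $j_m\le i+L+\ell-m\le j$. The isometries
$J_e^\pm$ of the remaining edges respect the intervals of length $2^j$. Hence
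$\pi$ is a window of order $m$ at height $j$, and \eqref{jm} yields
\begin{equation}\label{local}
\limsup_{i\to\infty}\|\pi_E(f)P_{[i,i+L]}\|\le\|\lambda(f)\|
\qquad\text{for every }L.
\end{equation}

Let $C>\|\lambda(f)\|$. Partition the integers into intervals $I$ of $L$
elements, and let $I^+$ be the $\ell$-neighbourhood of $I$. If $\xi$ is supported
in sufficiently high layers, then \eqref{local} gives
$$\|\pi_E(f)\xi\|^2=\sum_I\|P_I\pi_E(f)P_{I^+}\xi\|^2
\le C^2\sum_I\|P_{I^+}\xi\|^2.$$
Averaging over the $L$ translates of the partition, we get
$\|\pi_E(f)\xi\|^2\le C^2(1+2\ell/L)\|\xi\|^2$. Each layer is finite dimensional,
so the essential norm is at most $C(1+2\ell/L)^{1/2}$. Now let $L\to\infty$ and
$C\to\|\lambda(f)\|$.
\end{proof}

\subsection{Recovering the representation of the quiver}
\begin{proposition}\label{rigid}
Let $u:H_E\to H_{E'}$ be a bounded operator. Suppose that $u^*u-1$ and all the
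operators $u\rho_E(\gamma)-\rho_{E'}(\gamma)u$, $\gamma\in F_n$, are compact.
Then there is an asymptotic embedding of $E$ in $E'$.
\end{proposition}
\begin{proof}
For $\xi\in E_v$, let $\iota_\xi:K_v\to H_E$ send $\eta$ to $\eta\otimes\xi$ in
sheet $0$. We use the same notation for $E'$. For a map $Y$ on a finite
dimensional space, write $\|Y\|_2=(\tr Y^*Y)^{1/2}$. Define $w_v:E_v\to E'_v$ by
$$\langle w_v\xi,\xi'\rangle=\tr(\iota_{\xi'}^*u\iota_\xi).$$
Then $\|w_v\|\le\|u\|$, and $\iota_{w_v\xi}$ is the orthogonal projection of
$u\iota_\xi$ onto $\{\iota_{\xi'}:\xi'\in E'_v\}$. Below, $\xi$ and $\xi'$ are
unit vectors, and all error terms are uniform in them.

{\em Step 1.} We claim that, as $v\to\infty$,
\begin{equation}\label{scalar}
\|u\iota_\xi-\iota_{w_v\xi}\|_2\to0\qquad\text{and}\qquad
\|u^*\iota_{\xi'}-\iota_{w_v^*\xi'}\|_2\to0.
\end{equation}
Let $\varepsilon_v$ be the maximum over $i$ of the norm of the restriction of
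$u\rho_E(h_i)-\rho_{E'}(h_i)u$ to $K_v\otimes E_v$ in sheet $0$. By compactness,
$\varepsilon_v\to0$. Put $Y=u\iota_\xi-\iota_{w_v\xi}$. Since
$\rho_E(h_i)\iota_\xi=\iota_\xi U_{v,h_i}$, and likewise for $E'$, we have
\begin{equation}\label{almost}
\|\rho_{E'}(h_i)YU_{v,h_i}^*-Y\|_2\le\varepsilon_v\qquad(0\le i<q).
\end{equation}
The sheets and $\ell^2(F_n)$ are invariant under $\rho_{E'}(h_i)$. So the
corresponding components $Y_0,\ldots,Y_{q-1},Y_\lambda$ of $Y$ also satisfy
\eqref{almost}.

Assume that $v$ occurs in none of the exceptional pairs of Lemma \ref{gap}. Fix
$s$. Put $Y'_s=Y_s$ or $Y'_s=\pi_{E'}(c)Y_s$, according as $I_s$ falls under the
first or the second case of \eqref{sheets}. Averaging \eqref{almost} over
$i\in I_s$ gives
$$\|\Theta Y'_s-Y'_s\|_2\le\varepsilon_v,\qquad\text{where}\quad
\Theta=\bigoplus_{v'}\Theta_{s,v',v}\otimes1_{E'_{v'}}.$$
By the definition of $w_v$, the component of $Y_0$ at $v'=v$ has partial trace
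zero. So Lemma \ref{gap} gives $\|\Theta Y'_s\|_2\le\frac12\|Y'_s\|_2$ for every
$s$, and therefore $\|Y_s\|_2\le2\varepsilon_v$.

By Fell's absorption principle and \cite{AO},
$$\Big\|\frac1k\sum_{i\in I_0}\lambda(h_i)\otimes\overline{U_{v,h_i}}\Big\|
=\frac{2\sqrt{k-1}}k\le\frac12.$$
Thus $\|Y_\lambda\|_2\le2\varepsilon_v$ as well. This proves the first half of
\eqref{scalar}. The argument used only that $u$ is a bounded intertwiner modulo
the compact operators. So it applies to $u^*$, and gives the second half.

{\em Step 2.} Since $u^*u-1$ is compact, $\|u\iota_\xi\|_2\to1$. By
\eqref{scalar}, $\|w_v\xi\|\to1$ uniformly in $\xi$. Hence
$\|w_v^*w_v-1\|\to0$.

{\em Step 3.} Let $e$ be an edge. For vectors $\zeta$ at $e^-$ and $\zeta'$ at
$e^+$, in either representation, define maps on $L_e$ by
$$A_\zeta=\iota_\zeta J_e^-,\qquad B_{\zeta'}=\iota_{\zeta'}U_{e^+,c}J_e^+.$$
By \eqref{pi} and \eqref{halmos},
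$$B_{\zeta'}^*\rho_E(c)A_\zeta=\langle T_e\zeta,\zeta'\rangle1_{L_e},$$
and similarly for $E'$. Now take $\xi\in E_{e^-}$ and $\xi'\in E'_{e^+}$. By
\eqref{scalar} and \eqref{fraction}, both $uA_\xi-A_{w_{e^-}\xi}$ and
$u^*B_{\xi'}-B_{w_{e^+}^*\xi'}$ tend to zero in the normalized Hilbert-Schmidt
norm of $L_e$. Consequently, as $e\to\infty$,
\begin{align*}
\tr\big(B_{\xi'}^*\rho_{E'}(c)uA_\xi\big)
&=\langle T'_ew_{e^-}\xi,\xi'\rangle+o(1),\\
\tr\big(B_{\xi'}^*u\rho_E(c)A_\xi\big)
&=\langle T_e\xi,w_{e^+}^*\xi'\rangle+o(1).
\end{align*}
The left hand sides differ by $o(1)$, because $u\rho_E(c)-\rho_{E'}(c)u$ is
compact. Hence $\|T'_ew_{e^-}-w_{e^+}T_e\|\to0$.
\end{proof}

\begin{theorem}\label{coding}
Let $E$ and $E'$ be representations of a layered quiver.
\begin{enumerate}
\item[(i)] $[\varphi_0]=0$ and
$[\varphi_{E\oplus E'}]=[\varphi_E]+[\varphi_{E'}]$.
\item[(ii)] If $E$ and $E'$ are asymptotically equivalent, then
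$[\varphi_E]=[\varphi_{E'}]$.
\item[(iii)] If $[\varphi_E]\le[\varphi_{E'}]$, then $E$ embeds asymptotically in
$E'$.
\item[(iv)] If $\dim E_v=\dim E'_v$ for all $v$, then
$[\varphi_E]=[\varphi_{E'}]$ if and only if $E$ and $E'$ are asymptotically
equivalent.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) We have $\pi_{E\oplus E'}\cong\pi_E\oplus\pi_{E'}$, and $\lambda$ represents
the zero of $Ext(C_r^*(F_n))$.

(ii) After conjugating by the unitary $\bigoplus_v1\otimes w_v$, we may assume
that $E_v=E'_v$ and $\|T_e-T'_e\|\to0$. The matrix \eqref{halmos} depends
uniformly continuously on $T_e$. So $R_E-R_{E'}$ is a direct sum of finite rank
operators whose norms tend to zero, and it is compact. Hence
$\rho_E(\gamma)-\rho_{E'}(\gamma)$ is compact for every $\gamma\in F_n$.

(iii) Suppose that a unitary carries $\varphi_E\oplus\psi$ to $\varphi_{E'}$. Its
restriction to $H_E$ satisfies the hypotheses of Proposition \ref{rigid}.

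(iv) One implication is (ii). For the other, take the maps $w_v$ given by (iii).
All but finitely many of them are invertible. Replace these by their unitary
polar parts, and the remaining ones by arbitrary unitaries.
\end{proof}

\section{Vector Bundles in $Ext(C_r^*(F_n))$}

\subsection{The embedding theorem}\label{cubes}
We give $\R^d$ the supremum norm, and we associate a layered quiver to $\R^d$.
Put $\kappa=2d+3$. Choose $j_0\ge\kappa$ and positive integers $\nu(j)\to\infty$,
$j\ge j_0$, such that
$$\nu(j+1)-\nu(j)\in\{0,1\}\qquad\text{and}\qquad
\big(2\nu(j)2^{\nu(j)}\big)^d\le\mu(j).$$
The vertices $v$ in layer $j$ correspond to the closed dyadic cubes $Q_v$ of side
$2^{-\nu(j)}$ contained in $[-\nu(j),\nu(j)]^d$. There is an edge from $v$ to
$v'\ne v$ when their layers differ by at most one and
$Q_v\cap Q_{v'}\ne\emptyset$. A vertex carries at most $6\cdot4^d\le2^\kappa$
ends of edges, so this is a layered quiver. Give each edge the weight
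$$\chi_e=\big(1+\operatorname{dist}(0,Q_{e^-})\big)^{-1}.$$

Let $X\subseteq\R^d$ be closed, and let $p:X\to\mathcal M_m(\C)$ be a continuous
projection-valued function. If $Q_v$ meets $X$, let $x_v$ be the
lexicographically least point of $X\cap Q_v$, and let $E_v$ be the range of
$p(x_v)$. Otherwise let $E_v=0$. Put
$$T_e=\chi_e\,p(x_{e^+})|_{E_{e^-}}$$
if both cubes meet $X$, and $T_e=0$ otherwise. We denote this representation by
$E(X,p)$.

\begin{lemma}\label{mesh}
Let $\mathcal P$ and $\mathcal P'$ be the range bundles of $p$ and $p'$.
\begin{enumerate}
\item[(i)] If $\mathcal P\cong\mathcal P'$, then $E(X,p)$ and $E(X,p')$ are
asymptotically equivalent.
\item[(ii)] If $E(X,p)$ embeds asymptotically in $E(X,p')$, then $\mathcal P$ is
isomorphic to a subbundle of $\mathcal P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only vertices whose cubes meet $X$ need to be considered.

(i) By polar decomposition, there is a continuous matrix function $y$ on $X$ with
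$y^*y=p$ and $yy^*=p'$. Put $w_v=y(x_v)$. For an edge $e$, write $x=x_{e^-}$ and
$x'=x_{e^+}$. Then
$$\|T'_ew_{e^-}-w_{e^+}T_e\|=\chi_e\|p'(x')y(x)-y(x')p(x)\|
\le2\chi_e\|y(x)-y(x')\|.$$
Far from the origin this is small because $\chi_e$ is small. On a bounded set it
tends to zero as $e\to\infty$, because $|x-x'|\to0$ and $y$ is uniformly
continuous there.

(ii) Regard the maps $w_v$ as matrices with $w_v=p'(x_v)w_vp(x_v)$. They are
uniformly bounded, and $\|w_v^*w_v-p(x_v)\|\to0$. On a bounded set the weights
are bounded below, so
$$\|p'(x_{e^+})w_{e^-}-w_{e^+}p(x_{e^-})\|\to0$$
there. By uniform continuity of $p$ and $p'$, it follows that
\begin{equation}\label{close}
\|w_{e^+}-w_{e^-}\|\to0\quad\text{as $e\to\infty$ with $Q_{e^-}$ in a bounded set.}
\end{equation}

Let $X_j=X\cap[-\nu(j),\nu(j)]^d$. For $v$ in layer $j$, normalize the functions
$$\max\big(0,\ 2^{-\nu(j)-2}-\operatorname{dist}(x,X\cap Q_v)\big)$$
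to a partition of unity $(\theta_v)$ on $X_j$. Put
$W(x,j)=\sum_v\theta_v(x)w_v$. Define $W(x,t)$ for $x\in X_j$ and $j\le t\le j+1$
by linear interpolation in $t$. Then $W$ is continuous.

The matrix $W(x,t)$ is a convex combination of matrices $w_v$ with $v$ in layers
$j$ and $j+1$. Any two of the cubes involved are at distance less than
$2^{-\nu(j)-1}$. Their corners lie on the grid of that mesh, so they meet. Thus
any two distinct vertices involved are joined by an edge. For any of these
vertices $v$, \eqref{close} shows that $W(x,t)-w_v\to0$ as $t\to\infty$,
uniformly for $x$ in a bounded set. Also $|x-x_v|\to0$. Hence
$Z(x,t)=p'(x)W(x,t)p(x)$ satisfies
$$\|Z(x,t)^*Z(x,t)-p(x)\|\to0\qquad(t\to\infty),$$
uniformly on bounded sets.

For each integer $r\ge0$, we can therefore choose $t_r$ such that $Z(x,t)$ is
defined, and injective on $\mathcal P_x$, whenever $|x|\le r$ and $t\ge t_r$.
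Choose a continuous function $t(x)$ on $X$ with $t(x)\ge t_{\lceil|x|\rceil}$.
Then $x\mapsto Z(x,t(x))$ is a fibrewise injective bundle map
$\mathcal P\to\mathcal P'$.
\end{proof}

\begin{theorem}\label{bundles}
Let $X$ be a locally compact, second countable Hausdorff space of finite covering
dimension. There is an injective monoid homomorphism
$\Psi_X:\Vect(X)\to Ext(C_r^*(F_n))$ such that
$\Psi_X(\mathcal P)\le\Psi_X(\mathcal P')$ if and only if $\mathcal P$ is
isomorphic to a subbundle of $\mathcal P'$. In particular,
$\Psi_X(\mathcal P)$ is not invertible when $\mathcal P\ne0$.
\end{theorem}
\begin{proof}
Such a space embeds as a closed subset of some $\R^d$. Every bundle $\mathcal P$
of bounded rank over it is a summand of a trivial bundle, and so is the range of
some $p$. Put
$$\Psi_X(\mathcal P)=[\varphi_{E(X,p)}].$$
This is well defined by Lemma \ref{mesh}(i) and Theorem \ref{coding}(ii). It is a
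monoid homomorphism by Theorem \ref{coding}(i).

A subbundle has an orthogonal complement, so $\mathcal P\subseteq\mathcal P'$
implies $\Psi_X(\mathcal P)\le\Psi_X(\mathcal P')$. The converse follows from
Theorem \ref{coding}(iii) and Lemma \ref{mesh}(ii). If
$\Psi_X(\mathcal P)=\Psi_X(\mathcal P')$, then each bundle embeds in the other.
Their ranks then agree at every point, so the embeddings are isomorphisms.
Finally, $\Psi_X(\mathcal P)\le0$ forces $\mathcal P=0$.
\end{proof}

\subsection{Algebraic consequences}
\begin{corollary}\label{alg}
The semigroup $Ext(C_r^*(F_n))$ has the following properties.
\begin{enumerate}
\item[(i)] For every $m\ge2$ there are $x,y$ such that, for $l\ge1$, $lx=ly$ if and
only if $m$ divides $l$.
\item[(ii)] There are $x,y$ with $x+y=3y$ but $x\ne2y$.
\item[(iii)] There are $x,y$ with $4x\le3y$ but $x\not\le y$.
\end{enumerate}
\end{corollary}
\begin{proof}
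By Theorem \ref{bundles}, it is enough to find such elements in some $\Vect(X)$.

(i) Let $X$ be a disc attached to a circle by a map of degree $m$. Bundles over
$X$ are classified by the rank and the first Chern class in
$H^2(X;\mathbb Z)=\mathbb Z/m\mathbb Z$. Take the trivial line bundle and a line
bundle whose Chern class is a generator.

(ii) We have $\pi_4(U(2))=\mathbb Z/2\mathbb Z$ and $\pi_4(U(3))=0$. So there is a
non-trivial bundle $x$ of rank two over $S^5$, while every bundle of rank three
is trivial. Let $y$ be the trivial line bundle.

(iii) As in \cite{Vi}, let $y$ be the product of two Hopf bundles over
$S^2\times S^2$, and let $x$ be the trivial line bundle. The Euler class of $y$
is nonzero, so $x\not\le y$. A bundle of rank six over a four dimensional complex
has a trivial summand of rank four.
\end{proof}

\section{The Complexity of the Classification Problem}

Give the unit ball of $B(\ell^2)$ the strong$^*$ topology, in which it is Polish.
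Let $\mathfrak E_n$ be the set of $n$-tuples of contractions whose images in the
Calkin algebra are the images of the generators of $F_n$ under an extension of
$C_r^*(F_n)$. Every extension is equivalent to one that arises in this way.
Membership in $\mathfrak E_n$ is expressed by prescribing the essential norms of
countably many $*$-polynomials, so $\mathfrak E_n$ is a Borel set. Equivalence of
extensions is expressed by one existential quantifier over the unitary group, so
it is an analytic subset of $\mathfrak E_n\times\mathfrak E_n$.

\subsection{Equivalence is complete analytic}
An analytic set is {\em complete} if every analytic set is its preimage under a
Borel map. The basic example is the set of trees with an infinite branch, inside
the Polish space of non-empty trees $\mathcal T\subseteq\mathbb N^{<\mathbb N}$
\cite{Ke}. We translate this set into a question about line bundles.

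Choose closed round discs $D_\sigma\subseteq S^2$, for
$\sigma\in\mathbb N^{<\mathbb N}$, such that for each $\sigma$ the discs
$D_{\sigma i}$, $i\in\mathbb N$, are pairwise disjoint and lie in
$\inte D_\sigma$. For a non-empty tree $\mathcal T$, put
$$X_{\mathcal T}=\big\{(z,t)\in S^2\times[0,\infty):z\notin\inte D_\sigma
\text{ for all }\sigma\in\mathcal T\text{ with }|\sigma|=\lfloor t\rfloor\big\}.$$
A point $(z,t)$ of $S^2\times[0,\infty)$ lies outside $X_{\mathcal T}$ exactly
when $z\in\inte D_\sigma$ for some $\sigma\in\mathcal T$ with $|\sigma|>t-1$.
This is an open condition on $(\mathcal T,z,t)$. In particular, $X_{\mathcal T}$
is a closed subset of $\R^4$. Let $\mathcal L$ be the Hopf line bundle, pulled
back to $S^2\times[0,\infty)$.

\begin{lemma}\label{tree}
The bundle $\mathcal L$ is trivial over $X_{\mathcal T}$ if and only if
$\mathcal T$ has an infinite branch.
\end{lemma}
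\begin{proof}
Suppose that $\mathcal T$ has an infinite branch. The discs along it have a
common point $z$, which is interior to each of them. Then $X_{\mathcal T}$ lies
in the contractible space $(S^2\setminus\{z\})\times[0,\infty)$, over which
$\mathcal L$ is trivial.

Conversely, let $\zeta$ be a nowhere vanishing section over $X_{\mathcal T}$. For
$\sigma\in\mathcal T$, the cylinder $\partial D_\sigma\times[|\sigma|,\infty)$ is
contained in $X_{\mathcal T}$. Let $\deg\sigma$ be the winding number of
$\zeta(\cdot,t)$ on $\partial D_\sigma$, computed in a trivialization of the Hopf
bundle over $D_\sigma$. It depends neither on $t\ge|\sigma|$ nor on the
trivialization. The section $\zeta(\cdot,0)$ is defined on all of
$S^2\setminus\inte D_\emptyset$, and the Hopf bundle is non-trivial. Hence
$\deg\emptyset\ne0$.

Let $\sigma\in\mathcal T$. The section $\zeta(\cdot,|\sigma|+1)$ is defined on the
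compact set
$$D_\sigma\setminus\bigcup_{\sigma i\in\mathcal T}\inte D_{\sigma i}.$$
Extend it continuously to $D_\sigma$ by Tietze's theorem. The zero set of the
extension is compact, and it is covered by the disjoint open discs
$\inte D_{\sigma i}$, $\sigma i\in\mathcal T$. So it meets only finitely many of
them, and $\deg\sigma$ is the sum of the corresponding numbers $\deg\sigma i$.
Thus every node of nonzero degree has a successor in $\mathcal T$ of nonzero
degree. Starting at $\emptyset$, we obtain an infinite branch.
\end{proof}

\begin{theorem}\label{analytic}
Equivalence of extensions of $C_r^*(F_n)$ is a complete analytic subset of
$\mathfrak E_n\times\mathfrak E_n$. In particular, it is not Borel.
\end{theorem}
\begin{proof}
Use the quiver of Section \ref{cubes} for $d=4$, which does not depend on
$\mathcal T$. Let $p:S^2\times[0,\infty)\to\mathcal M_2(\C)$ be a projection with
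range $\mathcal L$. Let $\varphi_{\mathcal T}$ and $\psi_{\mathcal T}$ be the
extensions attached to $E(X_{\mathcal T},p)$ and $E(X_{\mathcal T},1)$. By
Theorem \ref{bundles} and Lemma \ref{tree}, they are equivalent if and only if
$\mathcal T$ has an infinite branch.

It remains to check that they depend on $\mathcal T$ in a Borel way. The set
$\{(\mathcal T,x):x\in X_{\mathcal T}\}$ is closed, and the cubes are compact. So
the condition $Q_v\cap X_{\mathcal T}\ne\emptyset$ is closed, and $x_v$ is a Borel
function of $\mathcal T$. Fix a Borel section of unit vectors of $\mathcal L$. It
gives each of the two Hilbert spaces an orthonormal basis, indexed by an infinite
subset of a fixed countable set, and this subset is a Borel function of
$\mathcal T$. Enumerating the subset in a fixed order identifies the space with
$\ell^2$. By \eqref{pi} and \eqref{halmos}, every matrix entry of every generator
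is then a Borel function of $\mathcal T$.
\end{proof}

\subsection{Countable structures}
An equivalence relation is {\em classifiable by countable structures} if it is
Borel reducible to the isomorphism relation on the countable structures of some
countable language. By Hjorth's theory of turbulence \cite{Hj}, the relation
$x-y\in c_0$ on $\R^{\mathbb N}$ is not classifiable in this sense.

\begin{theorem}\label{turb}
Extensions of $C_r^*(F_n)$ are not classifiable by countable structures.
\end{theorem}
\begin{proof}
Take the quiver with one vertex and one loop in each sufficiently high layer. A
sequence $t\in[0,1]^{\mathbb N}$ defines a representation with $E_v=\C$, in which
the $i$-th loop acts by $t_i$. The resulting extension depends continuously on
$t$. By Theorem \ref{coding}(iv), two sequences $t,t'$ give equivalent extensions
if and only if $t-t'\in c_0$.

For $x\in\R^{\mathbb N}$, put $t(x)_{i,l}=\max(0,1-|x_i-l|)$, where
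$(i,l)\in\mathbb N\times\mathbb Z$. Identify $\mathbb N\times\mathbb Z$ with
$\mathbb N$. Then $t(x)-t(y)\in c_0$ if and only if $x-y\in c_0$. So the latter
relation is Borel reducible to equivalence of extensions.
\end{proof}

\begin{remark}
Proposition \ref{rigid} requires $u$ to be an isometry only modulo the compact
operators. Hence Theorems \ref{bundles}, \ref{analytic} and \ref{turb} remain
true, with the same proofs, when equivalence of extensions is implemented by
unitaries of the Calkin algebra.
\end{remark}

\end{document}
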